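\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\kg}{\mathfrak{k}} \nc{\hg}{\mathfrak{h}}
\nc{\lgo}{\mathfrak{l}} \nc{\mg}{\mathfrak{m}} \nc{\pg}{\mathfrak{p}}
\nc{\qg}{\mathfrak{q}} \nc{\sg}{\mathfrak{s}} \nc{\tg}{\mathfrak{t}}
\nc{\zg}{\mathfrak{z}} \nc{\ag}{\mathfrak{a}} \nc{\ngo}{\mathfrak{n}}
\nc{\sug}{\mathfrak{su}} \nc{\sog}{\mathfrak{so}} \nc{\spg}{\mathfrak{sp}}
\nc{\slg}{\mathfrak{sl}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\HH}{\mathbb{H}} \nc{\ZZ}{\mathbb{Z}}
\nc{\SU}{\mathrm{SU}} \nc{\SO}{\mathrm{SO}} \nc{\Spe}{\mathrm{Sp}} \nc{\Un}{\mathrm{U}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\ip}{\langle\cdot,\cdot\rangle}
\nc{\unm}{\tfrac12} \nc{\unc}{\tfrac14}
\nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}} \nc{\tr}{\operatorname{tr}}
\nc{\Id}{\operatorname{Id}} \nc{\pr}{\operatorname{pr}} \nc{\Sym}{\operatorname{Sym}}
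\nc{\Hom}{\operatorname{Hom}} \nc{\Ricci}{\operatorname{Ric}} \nc{\ricci}{\operatorname{Rc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Negative Ricci curvature and topology]{Negative Ricci curvature and the topology of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in each dimension there are only finitely many diffeomorphism types of homogeneous Riemannian manifolds with negative, or even non-positive, Ricci curvature. In large dimension $n$, the number of simply connected ones lies between $n^{cn}$ and $n^{Cn}$. On the other hand, the product of any compact homogeneous space $K/H$ with a large enough Euclidean space has a homogeneous metric of negative Ricci curvature. Up to an error bounded in terms of $\dim K/H$, the Euclidean dimension needed is the least dimension of a representation in which the isotropy group is open in the stabilizer of a quadratic form. For non-unimodular groups with abelian isotropy we obtain an exact criterion.
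\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper is about the question of which manifolds carry a homogeneous Riemannian metric of negative Ricci curvature. The two neighboring questions have opposite answers. Without homogeneity, every manifold of dimension at least three has a complete metric with $\Ricci<0$ (see \cite{Lo}). A homogeneous manifold with negative sectional curvature is diffeomorphic to $\RR^n$ (see \cite{Ko}), and so is a homogeneous Einstein manifold with $\Ricci<0$, by the solution of the Alekseevskii conjecture in \cite{BL}.

Most of the work on homogeneous Ricci negative metrics concerns Lie groups (see the survey \cite{LW2}). There are semisimple examples (\cite{DL}, \cite{DLM}, \cite{DnL}) and solvable ones (\cite{NN}, \cite{DeL}). Will found in \cite{W1}, \cite{W2} a third kind, of the form $(\RR\times K)\ltimes V$ with $K$ compact, and observed that they have new topological types. E.~Lauret and Will \cite{LW1} then reached every compact semisimple Lie algebra, which led them to conclude that for Lie groups there are almost no topological obstructions. Recently Li \cite{Li} proved that any faithful representation $V$ of such an algebra can be used. Much less is known when the isotropy is not trivial. There are examples in \cite{N}, and there are restrictions on the transitive group: it is semisimple if it is unimodular (\cite{D}), and it has no compact normal subgroup of positive dimension (\cite{JP}).

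Our main result is that negative Ricci curvature does strongly restrict the topology of a homogeneous space. All manifolds in this paper are connected.

\begin{theorem}\label{finite}
For each $n$, there are only finitely many diffeomorphism types of $n$-dimensional homogeneous Riemannian manifolds with $\Ricci\le 0$. Moreover, there are constants $0<c<C$ such that, for all large $n$, the simply connected ones fall into at most $n^{Cn}$ diffeomorphism types, and the simply connected ones with $\Ricci<0$ represent at least $n^{cn}$ homotopy types.
\end{theorem}

No assumption is made on the transitive group, the isotropy or the pinching of the curvature. Finiteness fails for $\Ricci>0$, because of the lens spaces $L(p,1)=\SU(2)/\ZZ_p$ and the simply connected Aloff--Wallach spaces $\SU(3)/S^1$ (see \cite{AW}). Their products with a hyperbolic plane show that it also fails for negative scalar curvature.

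The restriction disappears when the dimension is allowed to grow, even for metrics which are arbitrarily close to being Einstein.

\begin{theorem}\label{stable}
Let $F=K/H$, where $K$ is a compact connected Lie group, and let $\epsilon>0$. For all large $m$, the manifold $F\times\RR^m$ admits a homogeneous metric with $-1-\epsilon<\Ricci<-1+\epsilon$.
\end{theorem}

Every homogeneous Riemannian manifold is diffeomorphic to such a product $F\times\RR^m$, so the problem is to find how large $m$ has to be. We say that a real representation $V$ of $K$ {\it detects} $H$ if $H$ is an open subgroup of the stabilizer of some quadratic form on $V$, and that it is {\it almost faithful} if its kernel is finite.

\begin{theorem}\label{criterion}
In what follows, $K$ denotes a compact connected Lie group, $H$ a closed subgroup and $V$ a non-zero real representation of $K$.
\begin{enumerate}
\item[(i)] Any homogeneous manifold with $\Ricci<0$ is diffeomorphic to some $K/H\times V$, where $V$ is almost faithful and $\kg\oplus V$ detects $H$.
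\item[(ii)] If $V$ detects $H$, then $K/H\times V\times\RR$ admits a homogeneous metric with $\Ricci<0$.
\item[(iii)] A manifold is diffeomorphic to a Ricci negative homogeneous space of a non-unimodular Lie group with compact abelian isotropy if and only if it is diffeomorphic to some $K/H\times V\times\RR$, where $H$ is abelian, $V$ is almost faithful and $\kg\oplus V$ detects $H$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) give the least dimension of a Ricci negative homogeneous space with the homotopy type of $F$, up to an error which depends only on $\dim F$ (see Corollary \ref{ef}). By Theorem \ref{finite}, this least dimension tends to infinity along any infinite family of distinct homotopy types. For lens spaces we compute it exactly.

\begin{theorem}\label{lens}
Let $p\ge 9$. Then $L(p,1)\times\RR^m$ admits a homogeneous metric with $\Ricci<0$ if and only if $m\ge p+3$ when $p$ is odd, and $m\ge 2\lceil p/4\rceil+2$ when $p$ is even.
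\end{theorem}

For unimodular groups there is a restriction which holds however large $m$ is. It applies in particular to the universal cover of any compact locally homogeneous manifold with $\Ricci<0$.

\begin{theorem}\label{unimod}
For each $d$ there is a finite list of compact $d$-manifolds with the following property. If $G$ is unimodular, $H$ is compact, $G/H$ has an invariant metric with $\Ricci<0$ and $d$ is the top degree of $H_*(G/H;\ZZ_2)$, then $G/H$ is diffeomorphic to $F\times\RR^m$ for some $F$ in the list.
\end{theorem}

The obstruction comes from Bochner's formula. It was used in \cite{JP} for the Killing fields of a normal subgroup. We apply it to right translations, and find that the isotropy group is open in the stabilizer of the metric, regarded as a quadratic form on the Lie algebra. The closest earlier result we know is Spiro's theorem \cite{S} that a locally homogeneous space with $\Ricci\le0$ is locally isometric to a homogeneous one. Roughly speaking, that theorem excludes isotropy tori of irrational slope, and Theorem \ref{finite} excludes all but finitely many rational slopes in the compact semisimple part of the group.

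The existence results use Will's groups. The deformation in Section \ref{RN} is, for trivial isotropy, the one in \cite{Li}, where it is also traced to formulas of Araujo. For part (iii) we combine it with the collapse of a torus bundle. Metrics with a short circle direction appear in the examples of \cite{N} and \cite{Li}.

We do not classify the pairs $(G,H)$ which admit Ricci negative metrics. Also, we do not determine the exact value of $m$ for every $F$: the criterion in (iii) does not extend as it stands to non-abelian isotropy (see Remark \ref{G2}).

\section{Preliminaries and notation}

\subsection{Homogeneous spaces}

In a homogeneous space $G/H$, the group $G$ will always be connected and $H$ compact. Any homogeneous Riemannian $n$-manifold can be written in this way with $G$ acting effectively, by taking the identity component of its isometry group. If the action is almost effective, then $\dim G\le n(n+1)/2$ and every torus in $G$ has dimension at most $n$.

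Let $K$ be a maximal compact subgroup of $G$ containing $H$. By the Malcev--Iwasawa theorem (see \cite[Ch.~XV, Theorem 3.1]{Ho}), $K$ is connected and there is an $\Ad(K)$-invariant decomposition $\ggo=\kg\oplus V$, $V=V_1\oplus\dots\oplus V_r$, such that $(v_1,\dots,v_r,k)\mapsto\exp v_1\cdots\exp v_r\,k$ is a diffeomorphism from $V\times K$ onto $G$. Hence
\begin{equation}\label{model}
G/H\ \text{ is diffeomorphic to }\ K/H\times V.
\end{equation}
In particular, $\dim K/H$ is the top degree of $H_*(G/H;\ZZ_2)$.

Fix an $\Ad(H)$-invariant decomposition $\ggo=\hg\oplus\pg$. An invariant metric on $G/H$ is an $\Ad(H)$-invariant inner product $\ip$ on $\pg$. For $X\in\pg$ we write $\ad_\pg X=\pr_\pg\circ\ad X|_\pg$, and $S(\cdot)$ denotes the symmetric part of an operator. Let $U\in\pg$ be the mean curvature vector, given by $\la U,X\ra=\tr\ad X$. By \cite[Corollary 7.38]{B}, the Ricci tensor is
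\begin{equation}\label{ricci}
\begin{aligned}
\ricci(X,X)={}&-\tr S(\ad_\pg X)^2+\unc\sum_{i,j}\la[X_i,X_j]_\pg,X\ra^2\\
&-\la[U,X]_\pg,X\ra+c_\hg(X,X),
\end{aligned}
\end{equation}
where $\{X_i\}$ is an orthonormal basis of $\pg$ and $c_\hg(X,X)=-\tr(\pr_\hg\circ(\ad X)^2|_\hg)$. Here we have written the Killing form as $\tr(\ad_\pg X)^2-2c_\hg(X,X)$. Note that $c_\hg$ does not depend on the metric.

The following elementary fact follows from the compactness of the unit sphere.

\begin{lemma}\label{forms}
Let $\Phi$ and $\Psi\ge0$ be quadratic forms on a finite dimensional real vector space. If $\Phi$ is negative definite on the kernel of $\Psi$, then $\Phi-\lambda\Psi$ is negative definite for all large $\lambda$.
\end{lemma}

\subsection{Representations of compact groups}\label{reps}

Representations are finite dimensional, and real unless otherwise stated. We use two standard facts about a compact Lie group $K$ (see \cite[Ch.~0, \S5 and Ch.~IV, \S1]{Br}). Every closed subgroup of $K$ is the stabilizer of a vector in some representation. In any given representation, the stabilizers of vectors fall into finitely many conjugacy classes.

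We give each representation $(V,\pi)$ of $K$ an invariant inner product, and identify quadratic forms with symmetric operators. The definition from the introduction then reads as follows.

\begin{definition}
$(V,\pi)$ {\it detects} a closed subgroup $H\subset K$ if there is a symmetric operator $A$ on $V$ which commutes with $\pi(H)$ and satisfies
$$\{Y\in\kg:[\pi(Y),A]=0\}=\hg.$$
\end{definition}

Every $H$ is detected by some representation: if $H$ is the stabilizer of $w$, use the form $\la w,\cdot\ra^2$. If $V$ detects $H$, then so does any representation containing $V$. Conversely, trivial summands can be removed.

\begin{lemma}\label{trivial}
If $K$ acts trivially on $\RR^j$ and $V\oplus\RR^j$ detects $H$, then $V$ detects $H$.
\end{lemma}

\begin{proof}
Let $P$ be an operator on $V\oplus\RR^j$ as in the definition. Let $V^H$ be the space of $H$-fixed vectors of $V$, and $V'$ its orthogonal complement in $V$. Then $P$ preserves $V^H\oplus\RR^j$ and $V'$. Define a symmetric operator $A$ on $V$ which equals $P$ on $V'$, and whose eigenvalues on $V^H$ are simple and different from those of $P|_{V'}$. It commutes with $\pi(H)$. If $\pi(Y)$ commutes with $A$, then it preserves the eigenlines in $V^H$, and so it vanishes on $V^H$ because it is skew-symmetric. It also preserves $V'$ and commutes with $P$ there. Thus $Y$ commutes with $P$, and $Y\in\hg$.
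\end{proof}

\begin{lemma}\label{count}
A compact semisimple Lie algebra of rank at most $n$ has at most $(n+2)^D$ inequivalent complex representations of dimension at most $D$. The same holds for real representations.
\end{lemma}

\begin{proof}
The irreducible representation with highest weight $\lambda=\sum a_i\omega_i$ has dimension at least $1+\sum a_i$. Indeed, for a principal $\slg(2,\CC)$ its highest weight vector has weight $\sum_{\alpha>0}\la\lambda,\alpha^\vee\ra\ge\sum a_i$. Encode this representation by the word in which each $\omega_i$ is written $a_i$ times, followed by a separating letter. By concatenation, any representation of dimension at most $D$ is encoded by a word of length at most $D$ in $n+1$ letters. Finally, a real representation is determined by its complexification.
\end{proof}

\section{Topological obstructions}\label{obs}

In this section $G$ acts almost effectively on $G/H$, which is endowed with an invariant metric, and $K$, $V$ are as in (\ref{model}). We regard the metric as the $\Ad(H)$-invariant positive semidefinite form
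$$Q(X,Y)=\la X_\pg,Y_\pg\ra,\qquad X,Y\in\ggo=\kg\oplus V,$$
whose kernel is $\hg$. Write $\kg=\sg\oplus\zg$, where $\sg=[\kg,\kg]$ and $\zg$ is the center. Let $S$ be the compact simply connected group with Lie algebra $\sg$, and let $H_S\subset S$ be the inverse image of $H$ under the homomorphism $S\to K$.

\begin{proposition}\label{bochner}
If $\Ricci\le0$, then $H_S$ is an open subgroup of the stabilizer of $Q$ in $S$. If $\Ricci<0$, then $H$ is an open subgroup of the stabilizer of $Q$ in $K$.
\end{proposition}

\begin{proof}
Both groups fix $Q$, so we only have to compare Lie algebras. Let $X\in\kg$ be such that $\Ad(\exp tX)$ preserves $Q$ for all $t$. Then it preserves the kernel $\hg$, and so $\exp tX$ normalizes the identity component $H_0$ of $H$. On the Riemannian covering $G/H_0$ of $G/H$, the maps
$$gH_0\mapsto g\exp(tX)H_0$$
are therefore well defined and commute with $G$. They are isometries because $\Ad(\exp tX)$ preserves $Q$. Their generator $\xi$ is a $G$-invariant Killing field, with value $X_\pg$ at the origin. Its length is constant, and Bochner's formula gives
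$$0=\unm\Delta|\xi|^2=|\nabla\xi|^2-\ricci(\xi,\xi).$$

If $\Ricci<0$, then $\xi=0$, that is, $X\in\hg$. If $\Ricci\le0$, then $\xi$ is parallel and its dual $1$-form is closed. The pull-back of this form to $G$ is the left-invariant form $Q(X,\cdot)$, and hence $Q(X,[\ggo,\ggo])=0$. For $X\in\sg$ this gives $Q(X,X)=0$, so $X\in\hg\cap\sg$.
\end{proof}

We also need the restrictions found in \cite{JP} and \cite{D}. We include the short proofs.

\begin{lemma}\label{known}
Suppose that $\Ricci<0$. Then $V$ is almost faithful. If $G$ is unimodular, then it is semisimple. If $G$ is not unimodular, then $V=V'\oplus\RR$, where $V'\ne0$ and $K$ acts trivially on $\RR$.
\end{lemma}

\begin{proof}
Let $X\in\kg$ satisfy $[X,V]=0$. The same holds for every element of $\Ad(K)X$, and $G$ is generated by $K$ and $\exp V$. So $\Ad(G)X=\Ad(K)X$ is compact, and the Killing field defined by $X$ attains its maximum length. Bochner's formula at a maximum point shows that the field is zero, hence $X=0$.

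Suppose that $G$ is unimodular, so that $U=0$, and that $\ngo\ne0$ is an abelian ideal of $\ggo$. For $X\in\ngo\cap\hg$, the operator $\ad X$ is both nilpotent and semisimple. Then $X$ is central, and $X=0$ by almost effectiveness. We may thus choose $\pg\supset\ngo$. Let $\{v_\alpha\}$ and $\{e_i\}$ be orthonormal bases of $\ngo$ and of its orthogonal complement in $\pg$. When (\ref{ricci}) is summed over the $v_\alpha$, the first term cancels with the contribution of the brackets $[e_i,v_\beta]$ to the second one, and $c_\hg$ vanishes. We get $\sum\ricci(v_\alpha,v_\alpha)=\unc\sum\la[e_i,e_j]_\pg,v_\alpha\ra^2\ge0$, a contradiction.

If $G$ is not unimodular, then $X\mapsto\tr\ad X$ is a non-zero $K$-invariant functional which vanishes on $\kg$. Let $V'$ be its kernel in $V$. If $V'=0$, then $\kg=0$ by the first assertion, and $\ggo=\RR$ would be unimodular.
\end{proof}

Theorem \ref{criterion}(i) follows from (\ref{model}), Proposition \ref{bochner} and Lemma \ref{known}.

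The center of $K$ can act on $V$ with arbitrarily large weights, so Proposition \ref{bochner} does not leave only finitely many pairs $(K,H)$. The next lemma shows that the center contributes only a finite ambiguity to the manifold $K/H$.

\begin{lemma}\label{torus}
$K/H$ is a bundle with fiber $S/H_S$ over a torus $T^b$. Given $b$ and the $S$-manifold $S/H_S$, there are only finitely many possibilities for the diffeomorphism type of $K/H$. If $\pi_1(K/H)$ is finite, then $K/H=S/H_S$.
\end{lemma}

\begin{proof}
Let $\widetilde H$ be the inverse image of $H$ in the covering group $S\times\zg$ of $K$, and let $\Lambda$ be its projection to $\zg$. This subgroup is closed because $S$ is compact, and it is cocompact because $K/H$ is compact. Therefore $\Lambda=\Lambda_0\oplus\Gamma$, where $\Lambda_0$ is a subspace and $\Gamma\simeq\ZZ^b$ is a lattice in a complement $\ag$ of $\Lambda_0$.

The group $S\times\ag$ is transitive on $K/H$, and its isotropy group $H'$ projects onto $\Gamma$ with kernel $H_S$. If $(s,\gamma)\in H'$, then $s$ normalizes $H_S$, and $\rho(\gamma)=sH_S$ defines a homomorphism
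$$\rho:\Gamma\to W=N_S(H_S)/H_S.$$
Here $W$ is the compact group of $S$-equivariant diffeomorphisms of $S/H_S$. Hence $K/H=(S/H_S\times\ag)/\Gamma$ is associated with the flat principal $W$-bundle over $T^b=\ag/\Gamma$ with holonomy $\rho$.

The set $\Hom(\ZZ^b,W)$ is real algebraic, so it has finitely many path components. A path in it defines a principal $W$-bundle over $T^b\times[0,1]$. The bundles at the two ends are then isomorphic as topological, and hence as smooth, principal bundles. So the diffeomorphism type of $K/H$ depends only on the path component of $\rho$. The last assertion holds because $\pi_1(K/H)$ maps onto $\ZZ^b$.
\end{proof}

\begin{proof}[Proof of finiteness in Theorem \ref{finite}]
Let $\dim G/H=n$ and $\Ricci\le0$. Since $\dim\ggo\le n(n+1)/2$, there are finitely many possibilities for the group $S$. By Lemma \ref{count}, there are finitely many for its representation on $\ggo$. For each of them, $\Sym^2\ggo^*$ has finitely many conjugacy classes of stabilizers, and each stabilizer is compact, so it has finitely many open subgroups. By Proposition \ref{bochner}, there are finitely many pairs $(S,H_S)$ up to isomorphism. Now apply Lemma \ref{torus} and (\ref{model}).
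\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{finite}]
Suppose in addition that $G/H$ is simply connected. By Lemma \ref{torus}, it is diffeomorphic to $S/H_S\times V$, and $H_S$ is connected. It is then enough to count the triples $(\sg,\hg_S,V)$ up to isomorphism, where $\hg_S$ is the Lie algebra of $H_S$. We know that $\sg$ has rank at most $n$, that $\dim V\le n$ and that $\dim(\sg\oplus V)\le n^2$. Moreover, $\sg\oplus V$ detects $H_S$ by Proposition \ref{bochner} and Lemma \ref{trivial}. Write $\hg_S=\hg'\oplus\tg$, where $\hg'$ is semisimple and $\tg$ is the center. Below, $C_1,C_2,\dots$ are absolute constants.

There are at most five compact simple Lie algebras of each rank. So there are at most $C_1^n$ choices for the abstract Lie algebras $\sg$ and $\hg'$. By Lemma \ref{count}, there are then at most $(n+2)^n$ choices for $V$.

Next we count the homomorphisms from $\hg'$ to a simple ideal $\sg_j$ of $\sg$, of rank $r_j$, up to automorphisms of $\sg_j$. If $\sg_j$ is $\sug(N)$, $\sog(N)$ or $\spg(N)$, such a homomorphism is determined up to conjugation by $\Un(N)$, $\mathrm{O}(N)$ or $\Spe(N)$ by the pull-back of the standard complex representation. Its dimension is at most $3r_j$, so there are at most $(n+2)^{3r_j}$ choices. If $\sg_j$ is exceptional, the homomorphism is non-zero on at most eight simple ideals of $\hg'$, of total rank at most eight. There are finitely many conjugacy classes of homomorphisms between two given semisimple Lie algebras, so we have at most $C_2(n+1)^8$ choices. Since $\sum r_j\le n$, there are at most $(n+2)^{C_3n}$ embeddings $\hg'\subset\sg$ up to automorphisms of $\sg$.

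It remains to choose $\tg$. Fix a maximal abelian subalgebra $\ag$ of the centralizer of $\hg'$ in $\sg$. After conjugating by an element of $S$ which centralizes $\hg'$, we have $\tg\subset\ag$, and then $\tg=\ag\cap\hg_S$. Thus $\tg$ is the stabilizer in $\ag$ of a quadratic form on $\sg\oplus V$. It is therefore the common kernel of some weights of $\ag$ on $\Sym^2(\sg\oplus V)^*\otimes\CC$. There are at most $n^4$ such weights, and at most $\dim\ag\le n$ of them are needed to define $\tg$. This leaves at most $(n^4+1)^n$ choices. The product of all these bounds is at most $n^{Cn}$.
\end{proof}

The lower bound is proved in Section \ref{graphs}.

\begin{proof}[Proof of Theorem \ref{unimod}]
Dividing by the compact kernel of the action, we may assume that $G$ is effective. It is then semisimple by Lemma \ref{known}. Choose a Cartan decomposition $\ggo=\kg_0\oplus\pg_0$ with $\kg\subset\kg_0$, and let $\theta$ be its involution. The connected subgroup with Lie algebra $[\kg_0,\kg_0]$ is compact and normalized by $K$, so it lies in $K$. Hence $\sg=[\kg_0,\kg_0]$.

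We first bound the weights of $\sg$ on $\ggo$ independently of $\ggo$. The centralizer in $\ggo$ of a maximal abelian subalgebra $\tg$ of $\kg_0$ is a $\theta$-stable Cartan subalgebra (see \cite[Proposition 6.60]{Kn}). The non-zero weights of $\tg$ on $\ggo^\CC$, and in particular the roots of $\kg_0$, are of the form $\bar\alpha=\unm(\alpha+\theta\alpha)$ with $\alpha$ a root of $\ggo^\CC$. If $\bar\alpha\ne0$, then $\alpha$ and $\theta\alpha$ are roots of the same length which are not opposite, so $|\bar\alpha|^2\ge\unc|\alpha|^2$. For any root $\beta$ we have $|\la\beta,\alpha\ra|\le\tfrac32|\alpha|^2$, and therefore
$$\frac{2|\la\bar\beta,\bar\alpha\ra|}{|\bar\alpha|^2}=\frac{|\la\beta,\alpha+\theta\alpha\ra|}{|\bar\alpha|^2}\le12.$$

Write $S=S_1\times S_2$, where $S_2$ is the product of the simple factors contained in $H_S$. Then $H_S=H_1\times S_2$, and $S_1$ acts almost effectively on $S/H_S=S_1/H_1$. So $\dim S_1\le d(d+1)/2$, and there are finitely many possibilities for $S_1$. By the bound above, the highest weights of $S_1$ on $\Sym^2\ggo^*$ have all their coefficients at most $24$. Let $R$ be the sum of the finitely many irreducible representations of $S_1$ with this property. Then $\Sym^2\ggo^*$ embeds in some $R^N$, and $Q$ becomes an $N$-tuple of vectors of $R$. Its stabilizer in $S_1$ is the pointwise stabilizer of their span, which is the stabilizer of a vector of $R^{\dim R}$.

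This last representation depends only on $S_1$, and $H_1$ is open in the stabilizer by Proposition \ref{bochner}. So there are finitely many pairs $(S_1,H_1)$. In the proof of Lemma \ref{torus} we have $b\le d$ and $W=N_{S_1}(H_1)/H_1$, and hence there are finitely many possibilities for $K/H$.
\end{proof}

\section{Ricci negative inner products}\label{RN}

Let $K$ be a compact connected Lie group and $(V,\pi)$ a representation of dimension $\nu>0$. Following \cite{W2}, we consider the group $G_V=(\RR\times K)\ltimes V$. Its Lie algebra is $(\RR Z\oplus\kg)\ltimes V$, where $V$ is abelian, $[Z,\kg]=0$ and $\ad Z|_V=\Id$. This group is not unimodular, and for any closed subgroup $L\subset K$, the space $G_V/L$ is diffeomorphic to $K/L\times V\times\RR$.

Let $\mg$ be the orthogonal complement of $\lgo$ in $\kg$ with respect to an $\Ad(K)$-invariant inner product, and put
$$\qg=\mg\oplus V\oplus\RR Z.$$
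We endow $\qg$ with an inner product for which this sum is orthogonal and $|Z|=1$, and which is $K$-invariant on $V$ and $\Ad(L)$-invariant on $\mg$.

Instead of varying the inner product we vary the bracket. Let $A$ be a symmetric operator on $V$ which commutes with $\pi(L)$. For $t\ge0$ and $a>0$, we replace the action of $\RR Z\oplus\kg$ on $V$ by
\begin{equation}\label{bracket}
[Z,v]=av,\qquad [Y,v]=\pi_t(Y)v,\qquad \pi_t(Y)=e^{tA}\pi(Y)e^{-tA}.
\end{equation}
The map given by $\Id$ on $\kg$, $e^{tA}$ on $V$ and $Z\mapsto Z/a$ is an $L$-equivariant isomorphism from the original Lie algebra onto the new one. Thus (\ref{bracket}) defines an invariant metric on $G_V/L$. We denote its Ricci tensor by $R_{t,a}$.

\begin{lemma}\label{base}
The subspaces $\mg$, $V$ and $\RR Z$ are orthogonal for $R_{t,a}$. For $Y\in\mg$ and $v\in V$,
$$
\begin{aligned}
R_{t,a}(Y,Y)&=\ricci_{K/L}(Y,Y)-\tr S(\pi_t(Y))^2,\\
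R_{t,a}(v,v)&=\unm\sum_i\la[\pi_t(Y_i),\pi_t(Y_i)^*]v,v\ra-\nu a^2|v|^2,\\
R_{t,a}(Z,Z)&=-\nu a^2,
\end{aligned}
$$
where $\{Y_i\}$ is an orthonormal basis of $\mg$. Moreover,
\begin{equation}\label{sinh}
\tr S(\pi_t(Y))^2\ge t^2\,|[A,\pi(Y)]|^2.
\end{equation}
\end{lemma}

\begin{proof}
We use (\ref{ricci}), where now $U=\nu aZ$. The map which is $-\Id$ on $V$ and $\Id$ on $\RR Z\oplus\kg$ is an isometric automorphism, so $R_{t,a}(V,\mg\oplus\RR Z)=0$.

For $X=Y+zZ$, the operator $\ad_\qg X$ is block diagonal, with blocks $\ad_\mg Y$, $\pi_t(Y)+za\Id$ and $0$. The other terms of (\ref{ricci}) are the same as those for $Y$ in $K/L$. Since $\tr\pi_t(Y)=0$, this gives the first and third formulas and $R_{t,a}(\mg,Z)=0$.

For $X=v$, the first two terms of (\ref{ricci}) are
$$-\unm\sum|\pi_t(Y_i)v|^2-\unm a^2|v|^2\quad\text{and}\quad\unm\sum|\pi_t(Y_i)^*v|^2+\unm a^2|v|^2.$$
The third is $-\nu a^2|v|^2$ and the last is zero.

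Finally, in an orthonormal basis of eigenvectors of $A$, with eigenvalues $\lambda_j$, we have $S(\pi_t(Y))_{jk}=\sinh(t(\lambda_j-\lambda_k))\,\pi(Y)_{jk}$. This implies (\ref{sinh}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}(ii)]
Take $L=H$ and let $A$ be an operator which detects $H$. Then $|[A,\pi(Y)]|^2$ is positive definite on $\mg$. By Lemma \ref{base}, for large $t$ the form $R_{t,a}$ is negative definite on $\mg$, whatever the value of $a$. With this $t$ fixed, it is negative definite on $V\oplus\RR Z$ for large $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Let $V\ne0$ detect $H$ by means of $A$, and take $L=H$. By (\ref{sinh}), the form $\tr S(\pi_1(Y))^2$ is an $\Ad(H)$-invariant inner product on $\mg$, and this is the one we use. We apply Lemma \ref{base} to
$$\widehat V=V^N\oplus\RR^j,\qquad\widehat A=A\oplus\dots\oplus A\oplus0,\qquad t=1,\qquad a^2=N/\dim\widehat V,$$
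where $0\le j<\dim V$. The operator $\Ricci+N\Id$ is then block diagonal. Its non-zero blocks are the Ricci operator of $K/H$ and $N$ copies of one operator on $V$, and neither depends on $N$. After multiplying the metric by $N$, all Ricci eigenvalues are $-1+O(1/N)$. Every large $m$ is of the form $\dim\widehat V+1$ with $N$ large.
\end{proof}

Let $F$ be a compact homogeneous Riemannian manifold of dimension $d$. We denote by $m(F)$ the least $m>0$ such that some Ricci negative homogeneous space of dimension $d+m$ is homotopy equivalent to $F$. We denote by $\delta(F)$ the least dimension of a non-zero representation which detects $H$, among all pairs $(K,H)$ with $K$ compact connected and $K/H$ homotopy equivalent to $F$.

\begin{corollary}\label{ef}
$\delta(F)-\unm d(d+1)\le m(F)\le\delta(F)+1$.
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{criterion}(ii). For the lower one, take $(K,H,V)$ as in Theorem \ref{criterion}(i), with $K/H$ homotopy equivalent to $F$ and $\dim V=m(F)$. Let $K_1$ be a closed connected normal subgroup of $K$ whose Lie algebra is complementary to that of the kernel of the action on $K/H$. Then $K_1$ is transitive and almost effective, so $\dim K_1\le d(d+1)/2$. As a representation of $K_1$, the space $\kg\oplus V$ detects $H\cap K_1$, and it is the sum of $\kg_1\oplus V$ and a trivial representation. By Lemma \ref{trivial}, $\delta(F)\le\dim\kg_1+\dim V$.
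\end{proof}

\section{Explicit examples}

\subsection{Spaces attached to graphs}\label{graphs}

Consider a finite simple graph without triangles, with vertex set $\mathcal V$ and edge set $\mathcal E$, and orient its edges in any way. Let $\Spe(1)$ be the group of unit quaternions, and put
$$K=\Spe(1)^{\mathcal V}\times\Spe(1)^{\mathcal E},\qquad H=\{((z_u)_{u\in\mathcal V},(z_uz_w)_{uw\in\mathcal E}):z_u\in\Un(1)\}.$$
The space $F=K/H$ is simply connected, of dimension $2|\mathcal V|+3|\mathcal E|$. We let $K$ act on
$$V=\bigoplus_{u\in\mathcal V}\operatorname{Im}\HH\ \oplus\ \bigoplus_{e\in\mathcal E}(\HH\oplus\HH)$$
by $p_u\mapsto q_up_uq_u^{-1}$ on the summand of $u$, and by $(x_e,y_e)\mapsto(q_ux_eq_w^{-1},q_ey_e)$ on the summand of $e=uw$.

\begin{lemma}\label{graphdet}
$V$ detects $H$.
\end{lemma}

\begin{proof}
Consider the quadratic form
$$\sum_u\la p_u,\mathbf{i}\ra^2+\sum_e\la x_e,\pr_\CC(y_e)\,\mathbf{j}\ra.$$
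It is $H$-invariant, because $z_u(\zeta\mathbf{j})z_w^{-1}=z_uz_w\zeta\mathbf{j}$ for $\zeta\in\CC$. An element $Y=((Y_u),(Y_e))$ of $\kg$ which annihilates the form annihilates each of its terms. The first sum gives $Y_u\in\RR\mathbf{i}$, so after subtracting an element of $\hg$ we may assume that every $Y_u$ is zero. The second sum then gives $\pr_\CC(Y_ey)=0$ for all $y\in\HH$, and hence $Y_e=0$.
\end{proof}

\begin{lemma}\label{graphcoh}
The ring $H^*(F;\RR)$ determines the graph up to isomorphism.
\end{lemma}

\begin{proof}
$F$ fibers over $B=(S^2)^{\mathcal V}$ with fiber $(S^3)^{\mathcal E}$. Let $\ell_u$ be the Hopf line bundle of the factor $u$, and $\xi_u$ its Euler class. Then $F$ is the fiber product of the unit sphere bundles of $(\ell_u\otimes\ell_w)^{\oplus2}$, $uw\in\mathcal E$, whose Euler classes are $(\xi_u+\xi_w)^2=2\xi_u\xi_w$. By the Serre spectral sequence, the $\xi_u$ form a basis of $H^2(F)$, and these Euler classes span the kernel of $H^4(B)\to H^4(F)$.

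Therefore $\sum c_u\xi_u$ has square zero in $H^4(F)$ if and only if $c_uc_w=0$ for all distinct non-adjacent $u,w$. As there are no triangles, the set of such classes is the union of the planes $\RR\xi_u+\RR\xi_w$, $uw\in\mathcal E$, and of the axes of the isolated vertices. So the edges are the planes in this set, and the vertices of degree at least two are the lines which lie in two or more of these planes. The remaining ends of edges are vertices of degree one, and $|\mathcal V|=\dim H^2(F)$. This recovers the graph.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{finite}]
Let $r=\lfloor(n-1)/43\rfloor\ge3$. Consider the bipartite graphs on two fixed sets of $r$ vertices in which every vertex of the first set has degree three. They have $|\mathcal V|=2r$ and $|\mathcal E|=3r$, and they represent at least
$$\binom r3^r\frac1{(2r)!}\ge\Big(\frac r{108}\Big)^r$$
isomorphism classes. For each of them, $\dim F+\dim V+1=43r+1\le n$. After adding a trivial representation to $V$, Lemma \ref{graphdet} and Theorem \ref{criterion}(ii) give a Ricci negative homogeneous $n$-manifold which is homotopy equivalent to $F$. By Lemma \ref{graphcoh}, non-isomorphic graphs give different homotopy types.
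\end{proof}

\subsection{Lens spaces}

Let $T\subset\SU(2)$ be the diagonal circle, with weights normalized so that those of $\CC^2$ are $\pm1$. We denote by $U_l$ the real irreducible representation with highest weight $l$. Its weights are $-l,-l+2,\dots,l$. Its dimension is $l+1$ if $l$ is even and $2l+2$ if $l$ is odd.

\begin{proof}[Proof of Theorem \ref{lens}]
Put $l=p+1$ if $p$ is odd and $l=2\lceil p/4\rceil$ if $p$ is even. Thus $l$ is even, $l\ge6$, and we have to show that the condition for existence is $m\ge l+2$.

The weights of $\Sym^2U_l^*$ are all the even integers between $-2l$ and $2l$, and they include a non-zero multiple of $p$. So there is a quadratic form on $U_l$ which is fixed by $\ZZ_p$ but not by $T$. Its stabilizer in $\sug(2)$ is an $\Ad(\ZZ_p)$-invariant subalgebra which does not contain the Lie algebra of $T$, and hence it is zero. Thus $U_l\oplus\RR^j$ detects $\ZZ_p$ for all $j\ge0$, and Theorem \ref{criterion}(ii) gives the metric for every $m\ge l+2$.

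Conversely, let $G/H$ be a Ricci negative homogeneous space of dimension $3+m$ which is homotopy equivalent to $L(p,1)$. We use the notation of Section \ref{obs}. Then $\dim K/H=3$, $\dim V=m$, and $K/H=S/H_S$ by Lemma \ref{torus}. The product $S_1$ of the simple factors of $S$ which act non-trivially on $K/H$ has dimension at most six. A compact $3$-manifold with a six-dimensional isometry group is $S^3$ or $\RR P^3$. Therefore $S_1=\SU(2)$, and its isotropy group is cyclic of order $p$, so we may take it to be $\ZZ_p\subset T$.

By Proposition \ref{bochner}, $Q$ is fixed by $\ZZ_p$ but not by $T$. Hence $T$ has weights $j,k$ on $\ggo^\CC$ such that $j+k$ is a non-zero multiple of $p$. As a representation of $\SU(2)$, $\ggo$ is the sum of $U_2$, $V$ and a trivial representation. So every weight of $\ggo$ other than $0,\pm2$ is a weight of $V$. We claim that
\begin{equation}\label{lensclaim}
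\dim V\ge l+1,\qquad\text{with equality only if }V=U_l.
\end{equation}
If $p$ is even, then $V$ contains some $U_i$ with $i\ge p/2$. Either $i$ is even and $i\ge l$, or $i$ is odd and $\dim U_i\ge p+2>l+1$. If $p$ is odd and $|j+k|\ge2p$, then $V$ contains some $U_i$ with $i\ge p$, and we conclude in the same way. The remaining case is that $p$ is odd and $|j+k|=p$, say with $j$ odd and $k$ even. If $|k|\le2$, then $\dim V\ge2|j|+2\ge2p-2$. Otherwise $\dim V\ge(2|j|+2)+(|k|+1)\ge p+4$. Both bounds exceed $l+1=p+2$, and (\ref{lensclaim}) follows.

Suppose that $V=U_l$. It has no trivial summand, so $G$ is semisimple by Lemma \ref{known}. Since $\kg$ acts faithfully on $V$ and only scalars commute with $\sug(2)$ on $U_l$, we have $\kg=\sug(2)$. This is a maximal compact subalgebra of $\ggo$, because $\ggo/\kg$ is irreducible and $G$ is not compact. It is not an ideal of $\ggo$. By the classification of real semisimple Lie algebras, $\ggo$ is $\slg(2,\CC)$ or $\slg(3,\RR)$. Then $\dim V\le5$, which contradicts $l\ge6$. Hence $m\ge l+2$.
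\end{proof}

\section{A more general construction}

When $H$ is abelian, we can replace the hypothesis that $V$ detects $H$ by the necessary condition of Section \ref{obs}. A torus may then act isometrically on $V$ for every $H$-invariant inner product, so that Lemma \ref{base} gives no negative curvature along it. We collapse this torus and, at the same rate, break its symmetry in the remaining directions.

\begin{theorem}\label{abelian}
Let $H\subset K$ be a closed abelian subgroup and let $V\ne0$ be almost faithful. Then $G_V/H$ admits an invariant metric with $\Ricci<0$ if and only if $\kg\oplus V$ detects $H$.
\end{theorem}

\begin{proof}
The action of $G_V$ is almost effective and $K$ is a maximal compact subgroup, so the condition is necessary by Proposition \ref{bochner} and Lemma \ref{trivial}. For the converse, we fix $K$-invariant inner products on $\kg$ and $V$.

\smallskip
\noindent{\it Step 1. The torus.}
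For a symmetric operator $P$ on $\kg\oplus V$ which commutes with $H$, let $A$ denote its block from $V$ to $V$. Consider the two conditions that the stabilizer of $P$ in $\kg$ is $\hg$, and that $A$ has the largest possible number of distinct eigenvalues. Each of them defines a non-empty Zariski open set, so we can choose $P$ satisfying both.

The eigenspaces $V_j$ of $A$ are then irreducible for $H$. As $H$ is abelian, they are lines or planes, and $H$ acts on the planes by rotations. Put
$$\lgo=\{X\in\kg:[\pi(X),A]=0\}\supset\hg.$$
Then $\pi(\lgo)\subset\bigoplus\sog(V_j)$. Since $\pi$ is injective on $\kg$, the algebra $\lgo$ is abelian and $H$ acts trivially on it. Also, $\pi(\lgo)$ vanishes on $V^H$, which is a sum of some of the lines $V_j$. Let $T$ be the identity component of the stabilizer of $A$. Then $L=HT$ is a compact abelian group with Lie algebra $\lgo$, and $\pi(L)$ commutes with $A$. We decompose orthogonally
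$$\kg=\hg\oplus\tg\oplus\mg,\qquad\lgo=\hg\oplus\tg,$$
and we use $\qg=\mg\oplus V\oplus\RR Z$ and the brackets (\ref{bracket}) as in Section \ref{RN}. For $X\in\lgo$, the operator $D_X=\ad X|_\qg$ is skew-symmetric, preserves the three summands, and does not depend on $t$ or $a$.

\smallskip
\noindent{\it Step 2. Breaking the symmetry.}
Let $\mathcal S$ be the space of symmetric operators on $\qg$ which commute with $H$, vanish on $Z$, and have zero block from $V$ to $V$. The torus $T$ acts on $\mathcal S$, and we claim that the kernel of the action of $\lgo$ is $\hg$.

Suppose that $X\in\lgo$ acts trivially on $\mathcal S$. Then $D_X$ commutes with the orthogonal projection onto any line in $\mg^H$, so it vanishes on $\mg^H$. Hence $X$ annihilates $(\kg\oplus V)^H=\lgo\oplus\mg^H\oplus V^H$, a space which contains $P(\lgo)$. So $X$ commutes with all the blocks of $P$ which start or end in $\lgo$. The remaining blocks form the sum of $A$ and an element of $\mathcal S$, so $X$ commutes with them too. Thus $X\in\hg$, as claimed.

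Since $T$ is a torus, a generic $E\in\mathcal S$ has stabilizer $\hg$ in $\lgo$. We fix such an $E$. The symmetric operators
$$C_X=[E,D_X]\in\mathcal S,\qquad X\in\tg,$$
are then non-zero for $X\ne0$.

\smallskip
\noindent{\it Step 3. The Ricci tensor.}
For $s,\eta>0$, we endow $\pg=\tg\oplus\qg$ with the $\Ad(H)$-invariant inner product
$$|X+Y|_s^2=s\eta\,|X|^2+|e^{sE}Y|^2,\qquad X\in\tg,\ Y\in\qg.$$
Together with (\ref{bracket}), it defines an invariant metric on $G_V/H$. We compute its Ricci tensor $\ricci_s$ as $s\to0$, keeping $\eta$, $t$ and $a$ fixed.

Let $\{X_\alpha\}$ be an orthonormal basis of $\tg$ for the original inner product, and let $\{e_i\}$ be an orthonormal basis of $\qg$ for $\ip_s$. Let $\Omega(Y,Y')$ be the $\tg$-component of $[Y,Y']$, for $Y,Y'\in\qg$. It depends only on the $\mg$-components of $Y$ and $Y'$. For $X\in\tg$, the operator $\ad_\pg X$ is zero on $\tg$ and equals $D_X$ on $\qg$. For $Y\in\qg$, the non-zero blocks of $\ad_\pg Y$ are
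$$\ad_\qg Y:\qg\to\qg,\qquad\Omega(Y,\cdot):\qg\to\tg,\qquad X\mapsto-D_XY:\tg\to\qg.$$
Since $EZ=0$, the mean curvature vector is $U=\nu aZ$ for every $s$. We also have $c_\hg(\tg,\pg)=0$ and
$$c_\lgo(Y,Y)=c_\hg(Y,Y)+\sum_\alpha\la\Omega(Y,D_{X_\alpha}Y),X_\alpha\ra.$$
Substituting in (\ref{ricci}), we obtain for $Y\in\qg$
$$\ricci_s(Y,Y)=R^s(Y,Y)+\frac1{2s\eta}\sum_\alpha\big(|D_{X_\alpha}^{*}Y|_s^2-|D_{X_\alpha}Y|_s^2\big)-\frac{s\eta}2\sum_i|\Omega(Y,e_i)|^2.$$
Here adjoints are taken with respect to $\ip_s$, and $R^s$ is the right hand side of (\ref{ricci}) evaluated for the decomposition $\lgo\oplus\qg$ and the inner product $\ip_s$ on $\qg$. In particular, $R^s\to R_{t,a}$.

The isometry $e^{sE}:(\qg,\ip_s)\to(\qg,\ip)$ conjugates $D_X$ to $D_X+sC_X+O(s^2)$. The commutator of this operator with its transpose is $2s[D_X,C_X]+O(s^2)$. If we put $\Theta=\sum_\alpha[D_{X_\alpha},C_{X_\alpha}]$, it follows that
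\begin{equation}\label{YY}
\lim_{s\to0}\ricci_s(Y,Y)=R_{t,a}(Y,Y)+\eta^{-1}\la\Theta Y,Y\ra.
\end{equation}

When one of the arguments is $X\in\tg$, only the first two terms of (\ref{ricci}) contribute, since $[U,X]=0$ and $[U,\qg]\subset V$. Let $\{Y_i\}$ be an orthonormal basis of $\mg$ for the original inner product. We get
\begin{equation}\label{XX}
\lim_{s\to0}s^{-2}\ricci_s(X,X)=-|C_X|^2+\tfrac{\eta^2}4\sum_{i,j}\la[Y_i,Y_j],X\ra^2,
\end{equation}
\begin{equation}\label{XY}
\lim_{s\to0}s^{-1}\ricci_s(X,Y)=-\tr(C_X\ad_\qg Y)+\tfrac\eta4\sum_{i,j}\la[Y_i,Y_j],X\ra\la[Y_i,Y_j]_\mg,Y\ra.
\end{equation}
The only non-zero blocks of $C_X$ are the one on $\mg$ and those between $\mg$ and $V$. This has two consequences. First, $\tr(C_X\ad_\qg Y)=0$ for $Y\in\mg$, because $\ad_\qg Y$ is then block diagonal and skew-symmetric on $\mg$. Second, (\ref{XY}) never depends on $a$, because $a$ only appears in the blocks of $\ad_\qg Y$ from $V\oplus\RR Z$ to $V$.

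\smallskip
\noindent{\it Step 4. Choice of the parameters.}
By (\ref{YY}), (\ref{XX}) and (\ref{XY}), the limit
$$\Phi(X+Y)=\lim_{s\to0}\ricci_s(s^{-1}X+Y,s^{-1}X+Y)$$
is a quadratic form on $\tg\oplus\mg\oplus V\oplus\RR Z$, which depends on $\eta$, $t$ and $a$.

Its restriction to $\tg$ is given by (\ref{XX}). By Step 2, it is negative definite for small $\eta$, and we fix such an $\eta$.

Its restriction to $\tg\oplus\mg$ does not depend on $a$. It depends on $t$ only through the term $-\tr S(\pi_t(Y))^2$ of $R_{t,a}$, which is at most $-t^2|[A,\pi(Y)]|^2$. By the definition of $\lgo$, the form $|[A,\pi(Y)]|^2$ is positive definite on $\mg$. So by Lemma \ref{forms} we can fix $t$ such that $\Phi$ is negative definite on $\tg\oplus\mg$.

Finally, by Lemma \ref{base}, $\Phi$ depends on $a$ only through $-\nu a^2$ times the squared norm of the component in $V\oplus\RR Z$. By Lemma \ref{forms} again, $\Phi$ is negative definite for large $a$. With these choices, $\ricci_s<0$ for all small $s>0$.
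\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}(iii)]
The condition is sufficient by Theorem \ref{abelian}. Conversely, let $G/H$ be Ricci negative, with $G$ non-unimodular and $H$ abelian. Dividing by the compact kernel of the action preserves both properties, so we may assume that $G$ is effective. By (\ref{model}) and Lemma \ref{known}, $G/H$ is diffeomorphic to $K/H\times V'\times\RR$, where $V'\ne0$ is almost faithful. By Proposition \ref{bochner} and Lemma \ref{trivial}, $\kg\oplus V'$ detects $H$.
\end{proof}

\begin{remark}\label{G2}
Theorem \ref{abelian} fails for non-abelian $H$. Take $K=\SO(7)$, $H=G_2$ and $V=\RR^7$. The orthogonal projection onto $\hg$ shows that $\kg$ detects $H$. Let $\mg$ be the orthogonal complement of $\hg$ in $\kg$, and consider any invariant inner product on $\pg=\mg\oplus V\oplus\RR Z$. Since $V$ is irreducible for $H$, the induced inner product on $\pg/\mg$ is $K$-invariant. The vector $U$ is fixed by $H$, so it is a multiple of $Z$. Summing (\ref{ricci}) over an orthonormal basis of $\mg$, we obtain the scalar curvature of $K/H$ plus $\unc\sum|\pr_\mg[e_i,e_j]_\pg|^2$, where $\{e_i\}$ is an orthonormal basis of $\mg^\perp$ and $\pr_\mg$ is the orthogonal projection. This sum is positive, because $\SO(7)/G_2$ is isotropy irreducible. So $G_V/H$ has no invariant metric with $\Ricci<0$.
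\end{remark}

\end{document}
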